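\documentclass[11pt,reqno]{article}
\usepackage{amssymb,amsmath,amsthm,fullpage}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\def\<{\langle}
\def\>{\rangle}
\def\eps{\varepsilon}
\def\E{\mathbb{E}}
\def\vE{\vec{\mathbb{E}}}
\def\bS{\mathbb{S}}
\def\reals{\mathbb{R}}
\def\SDP{{\sf SDP}}
\def\OPT{{\sf OPT}}
\def\sG{{\sf G}}
\def\sV{{\sf V}}
\def\sL{{\sf L}}
\def\sT{{\sf T}}
\def\cE{\mathcal{E}}
\def\cQ{\mathcal{Q}}
\def\cP{\mathcal{P}}
\def\Ac{A^{\rm cen}}
\def\bone{\mathbf{1}}
\def\Var{{\rm Var}}
\def\Cov{{\rm Cov}}
\def\av{{\rm av}}
\def\dist{{\rm dist}}
\def\ER{Erd\H{o}s-R\'enyi }

\title{The Exact Value and Detection Threshold\\ of Semidefinite Programs on Sparse Random Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

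\begin{abstract}
Let $A$ be the adjacency matrix of an \ER graph with $n$ vertices and average degree $d$, and maximize $\<A-\E A,X\>/n$ over correlation matrices $X$. We show that the value of this semidefinite program (SDP) converges for \emph{every fixed} $d$. The limit is given by a variational problem on the Poisson Galton-Watson tree and is approached by local algorithms. For large $d$ it equals $2\sqrt d\,\big(1-\frac{5}{8d}-\frac{15}{128d^2}+O(d^{-3})\big)$.

We also find the limit in the two-groups planted partition model, and the exact signal-to-noise ratio $\lambda_c(d)$ at which it separates from the \ER value. For every $d>1$, $\lambda_c(d)$ is strictly larger than the information-theoretic threshold $1$. Moreover $\lambda_c(d)=1+\frac1{8d}+O(d^{-2})$, the expansion predicted by Javanmard, Montanari and Ricci-Tersenghi.

The proof combines $(i)$ convex duality on the limiting tree; $(ii)$ an entropy inequality that carries dual witnesses from the tree to the graph; $(iii)$ a comparison of two random walks on the tree.
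\end{abstract}

\section{Introduction and main results}

\subsection{Background}

For a symmetric matrix $M\in\reals^{n\times n}$, let
\[
\SDP(M)=\max\{\<M,X\>:\ X\succeq0,\ X_{ii}=1\text{ for all }i\}.
\]
We study this quantity for the planted partition model $G_n\sim\sG(n,a/n,b/n)$, with $a\ge b\geq 0$ and $n$ even. The vertices receive uniformly random balanced labels $\sigma_i\in\{\pm1\}$. Given the labels, edges appear independently, with probability $a/n$ between equal labels and $b/n$ otherwise. We use the parameters
\[
d=\frac{a+b}2,\qquad \lambda=\frac{a-b}{2\sqrt d}\in[0,\sqrt d],\qquad \theta=\frac{\lambda}{\sqrt d},
\]
and write $\Ac=A_{G_n}-(d/n)\bone\bone^{\sT}$. The case $\lambda=0$ is the \ER graph $\sG(n,d/n)$. The planted model can be told from $\sG(n,d/n)$ with high probability when $\lambda>1$, and cannot when $\lambda<1$ \cite{MNS15,MNS18,Mas14}.

Montanari and Sen \cite{MS16} proved that $\SDP(\pm\Ac)/n=2\sqrt d\,(1+o_d(1))$ for $\lambda=0$, and that the SDP value detects the partition once $\lambda>1+o_d(1)$. The sharpest bounds we know are due to Fan and Montanari \cite{FM17}. For $\lambda=0$ and $d>1$ they showed
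\begin{equation}\label{eq:FM}
2\sqrt d\Big(1-\frac1{d+1}\Big)\le\liminf_{n\to\infty}\frac{\SDP(\Ac)}n\le\limsup_{n\to\infty}\frac{\SDP(\Ac)}n\le2\sqrt d\Big(1-\frac1{2d}\Big).
\end{equation}
They also gave a better lower bound, which behaves as $2\sqrt d\,(1-\frac5{8d}+o(1/d))$, and proved detection for $\lambda>\min(2-d^{-1},1+Cd^{-1/4})$. Their lower bounds come from local algorithms, and they asked whether such algorithms solve the SDP. On the heuristic side, Javanmard, Montanari and Ricci-Tersenghi \cite{JMR16} used the cavity method to predict an SDP threshold that is strictly above $1$ and equals $1+\frac1{8d}+O(d^{-2})$.

These works leave three questions. Does $\SDP(\Ac)/n$ converge, and to what? Are local algorithms optimal? Where is the detection threshold? We answer all three at every fixed degree.

\subsection{Main results (I): The limiting value}

The local limit of $(G_n,\sigma)$ is the Galton-Watson tree $(T,o)$ with ${\rm Poisson}(d)$ offspring. The label $\sigma_o$ is uniform, and the products $\sigma_i\sigma_j$ along edges are i.i.d.\ with mean $\theta$. A \emph{vertex function} is a measurable function $f$ of the isomorphism class of a rooted labelled tree, and $f_i$ is its value when the root is moved to $i$. For a random field $F$ on $T$, with values in $\reals^N$, set
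\[
\cE(F)=\E\sum_{j\sim o}\<F_o,F_j\>-d\,\|\E F_o\|^2 .
\]
An integrable vertex function $D$ is \emph{$\pm$-feasible} if
\begin{itemize}
\item[(F1)] almost surely, $\sum_iD_i\phi_i^2\ge\<\phi,A_T\phi\>$ for all finitely supported $\phi:T\to\reals$;
\item[(F2)] $\E[D_of_o^2]\ge\pm\cE(f)$ for all bounded real vertex functions $f$.
\end{itemize}
Since trees are bipartite, (F1) is unchanged if $A_T$ is replaced by $-A_T$. Define
\begin{equation}\label{eq:V}
\sV_\pm(d,\lambda)=\inf\{\E D_o:\ D\text{ is $\pm$-feasible}\}.
\end{equation}

Now give the vertices i.i.d.\ standard normal marks $z_i$. A \emph{local algorithm} outputs $F_i\in\reals^N$, a function of the labelled and marked ball of fixed radius around $i$, such that $\E_z\|F_i\|^2=1$. On a finite graph it yields the feasible point $X_{ij}=\E_z\<F_i,F_j\>$. This is the notion used in \cite{FM17}, except that we allow vector outputs.

\begin{theorem}\label{thm:Main}
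Fix $d>0$ and $\lambda\in[0,\sqrt d]$. For either sign, almost surely,
\[
\lim_{n\to\infty}\frac1n\SDP(\pm\Ac)=\sV_\pm(d,\lambda)=\sup\{\pm\cE(F):\ F\text{ a local algorithm}\}.
\]
The infimum in \eqref{eq:V} has a unique minimizer $D$, and $0\le D_o\le\deg(o)+d$. For $\lambda=0$ the labels can be omitted from all the definitions.
\end{theorem}

In particular, local algorithms solve the SDP on $\sG(n,d/n)$ to any desired accuracy. For $\lambda>0$ the algorithms see the labels, and serve only to describe the limit. The next result evaluates \eqref{eq:V} for large degree.

\begin{theorem}\label{thm:Large}
As $d\to\infty$,
\[
\sV_\pm(d,0)=2\sqrt d\,\Big(1-\frac5{8d}-\frac{15}{128\,d^2}+O(d^{-3})\Big).
\]
\end{theorem}

\begin{remark}
Thus the coefficient $5/8$ in the lower bound of \cite{FM17} is correct, and the coefficient $1/2$ in \eqref{eq:FM} is not tight.
\end{remark}

\subsection{Main results (II): Hidden partition problem}

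Let $D^*$ be the minimizer for $\sV_+(d,0)$. It is a function of the unlabelled tree. Let $\Gamma^\eps=(D^*+\eps-A_T)^{-1}$ be its Green function (see Section \ref{sec:Dual}), and let $|v|=\dist(o,v)$. Define
\begin{equation}\label{eq:rho}
\rho(d)=\sup_{\eps>0}\ \limsup_{\ell\to\infty}\Big(\E\sum_{|v|=\ell}\Gamma^\eps_{ov}\Big)^{1/\ell},\qquad \lambda_c(d)=\frac{\sqrt d}{\rho(d)} .
\end{equation}

\begin{theorem}\label{thm:Threshold}
Let $d>1$ and $\lambda\in[0,\sqrt d]$. If $\lambda\le\lambda_c(d)$, then $\sV_+(d,\lambda)=\sV_+(d,0)$. If $\lambda>\lambda_c(d)$, then $\sV_+(d,\lambda)>\sV_+(d,0)$.
\end{theorem}

\begin{theorem}\label{thm:Gap}
$(a)$ For every $d>1$, we have $\lambda_c(d)>1$.

$(b)$ As $d\to\infty$, we have $\lambda_c(d)=1+\dfrac1{8d}+O(d^{-2})$.
\end{theorem}

\begin{remark}
Consider the test that reports a planted partition when $\SDP(\Ac)\ge cn$. Above $\lambda_c$, it succeeds with high probability for every $c$ strictly between $\sV_+(d,0)$ and $\sV_+(d,\lambda)$. At or below $\lambda_c$, the SDP values under the two hypotheses agree up to $o(n)$, so the test fails for every $c\ne\sV_+(d,0)$. The large-degree assumption in \cite[Theorem 3]{MS16} therefore cannot be removed.
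\end{remark}

Section \ref{sec:Related} reviews other work, Section \ref{sec:Strategy} presents the tools, and Section \ref{sec:Other} contains complements. The proofs are in the appendices.

\subsection{Notations}

We write $k_i$ for the degree of $i$. Functions $\phi_{ij}$ of a directed edge are defined in the same way as vertex functions, and we put
\[
\vE\,\phi_{oo'}=\frac1d\,\E\sum_{j\sim o}\phi_{oj},\qquad \av_i(\phi)=\frac1{k_i}\sum_{j\sim i}\phi_{ij}.
\]
Under $\vE$, the tree consists of two independent Galton-Watson trees joined by the edge $oo'$. Norms $\|\cdot\|_2$ of random variables refer to $\vE$.

We use the mass transport principle $\E\sum_v\phi(o,v)=\E\sum_v\phi(v,o)$, see \cite{AL07}. In particular, $\vE$ is symmetric in $o,o'$. We also use the identity $\E\sum_{|v|=\ell}\phi(T,o,v)=d^\ell\,\bS_\ell\,\phi$. Here $\bS_\ell$ is the law of a path $o=v_0,\dots,v_\ell=v$ with independent Galton-Watson trees $T_0,\dots,T_\ell$ rooted at its vertices.

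The symbol $O(d^{-\infty})$ means $O(d^{-p})$ for every $p$. The constants $C,c>0$ may change from line to line.

\section{Further related literature}\label{sec:Related}

Exact SDP values were known in models with finitely many local types. Random regular graphs are treated in \cite{MS16}. Musipatla, O'Donnell, Schramm and Wu \cite{MOSW21} treat randomly signed lifts of a fixed base, using the spectral theorem of Bordenave and Collins \cite{BC19}. Their answer is also a pair of dual problems on an infinite graph, and it is the closest precedent for Theorem \ref{thm:Main}. In our setting there are infinitely many local types, and there are no random signs. The absence of signs is what gives rise to condition (F2).

Our entropy argument belongs to the theory of typical processes. Backhausz and Szegedy \cite{BS19} used entropy inequalities and Gaussian smoothing to study almost eigenvectors of random regular graphs; see \cite{BBS21,DM26} for extensions. The rematching of coloured half-edges in Appendix \ref{app:Entropy} comes from Bordenave and Caputo \cite{BCa15}. The determinant identity \eqref{eq:Bethe} is a random-tree version of a formula in \cite{BBGSS24}.

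The witness in Appendix \ref{app:Large} is a weighted Bethe Hessian \cite{SKZ14}; the unweighted one gives the upper bound in \eqref{eq:FM}. The lower bound in that appendix extends the harmonic-measure bound of \cite{FM17} to general Markov kernels. Theorem \ref{thm:Gap}$(a)$ is analogous to the dimension drop of harmonic measure \cite{LPP95}.

Moitra, Perry and Wein \cite{MPW16} showed that a monotone adversary can raise the recovery threshold above $1$. This gave indirect evidence that the present SDP is suboptimal. Larger semidefinite programs, built on statistics of long paths, do reach $\lambda=1$ \cite{BMR21,DdNS21}.

\section{Proof strategy}\label{sec:Strategy}

The argument has three steps.
\begin{description}
\item[Step 1: Dualize.] On the tree, the best value of a local algorithm equals $\E D_o$ for some feasible $D$.
\item[Step 2: Transfer.] Every feasible $D$ bounds the SDP value of $G_n$. A limit of SDP solutions splits into its conditional mean given the tree and a remainder. Condition (F2) controls the first part. An entropy inequality shows that (F1) controls the second.
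\item[Step 3: Analyze.] The planted partition raises the value exactly when $D^*$ violates (F2) on the labelled tree. This leads to \eqref{eq:rho}, which we estimate by comparing two random walks.
\end{description}

\subsection{Green functions and duality}\label{sec:Dual}

Let $D$ satisfy (F1) and let $\eps>0$. Define $\Gamma=\Gamma^\eps$ as the increasing limit of the inverses of $D+\eps-A_T$ restricted to finite subtrees. Equivalently, $\Gamma_{uv}$ is the sum over walks from $u$ to $v$ of the product of $(D_i+\eps)^{-1}$ over the vertices visited. Then
\[
\Gamma_{uv}>0,\qquad \sum_v\Gamma_{uv}^2\le\eps^{-2},\qquad (D+\eps-A_T)\Gamma_{\cdot v}=\delta_v.
\]
Put $r_i=1/\Gamma_{ii}$. For an edge $ij$, let $g_{ij}$ be the Green function at $(i,i)$ after that edge is deleted, and let $t_{ij}=\sqrt{g_{ij}g_{ji}}<1$. Schur complements give the standard identities
\begin{gather}
D_i+\eps=r_i+\sum_{j\sim i}g_{ji},\qquad \frac1{g_{ij}}=r_i+g_{ji},\qquad r_ir_j=(t_{ij}^{-1}-t_{ij})^2,\label{eq:Schur}\\
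\Gamma_{iv}=g_{ij}\Gamma_{jv}\ \text{ for $v$ behind $j$},\qquad \Gamma_{uv}=(r_ur_v)^{-1/2}\prod_{e\in[u,v]}t_e .\label{eq:Product}
\end{gather}
Here `behind $j$' means in the component of $j$ after deleting $ij$, and $[u,v]$ is the path from $u$ to $v$. The same identities hold on a subforest of $T$, with $g=t=0$ on the missing edges (to which the second and third identities in \eqref{eq:Schur} do not apply).

Let $\sL_\pm$ denote the supremum in Theorem \ref{thm:Main}.

\begin{lemma}\label{lem:Dual}
There is a $\pm$-feasible $D$ with $0\le D_o\le k_o+d$ and $\E D_o=\sL_\pm$.
\end{lemma}

The next lemma says that (F1) controls fields built from independent noise. An \emph{environment} is a random decoration of $T$ that satisfies the mass transport principle, such as the labels or a Bernoulli percolation.

\begin{lemma}\label{lem:Marks}
Let $D$ satisfy {\rm (F1)}. Suppose the tree and an environment determine, equivariantly, a countable family of nonempty vertex sets, called sites. Suppose the sites carry i.i.d.\ marks, and that almost surely $\sum_{v\in C}\Gamma^\eps_{iv}<\infty$ for all $\eps>0$, all vertices $i$ and all sites $C$. Let $F$ be an equivariant field which, given the tree and the environment, has mean zero and bounded second moment. Then $|\cE(F)|\le\E[D_o\|F_o\|^2]$.
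\end{lemma}

\subsection{An entropy inequality}

On a labelled multigraph, define messages along directed edges as follows. Let $m^0(i\to j)=\sigma_i$. Let $m^{h+1}(i\to j)$ consist of $\sigma_i$ and the multiset of the messages $m^h$ that enter $i$ along the other edges. The \emph{colour} of a directed edge is $c^h_{ij}=(m^h(i\to j),m^h(j\to i))$. The \emph{type} $\tau^h_i$ consists of $\sigma_i$ and the multiset of all messages $m^h$ entering $i$. On $T$, we let $c^\infty$ and $\tau^\infty$ be the whole labelled tree, rooted at the edge or at the vertex.

Let $x^{(n)}\in[-1,1]^n$ be a function of $(G_n,\sigma)$. A \emph{limit process} $(T,\sigma,x)$ is a subsequential local limit of $(G_n,\sigma,x^{(n)})$, for a fixed realization of the graph sequence. Limit processes exist by compactness.

\begin{theorem}\label{thm:Entropy}
Almost surely, every limit process has the following property.

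Let $S\subseteq T$ be a set of vertices of uniformly bounded degree whose indicator is a vertex function. Let $A'$ be the adjacency matrix of the forest induced on $S$, and let $D'$ be a bounded vertex function with $D'-A'\succeq0$. Let $r,g$ be the limits as $\eps\downarrow0$ of the quantities associated with $D'+\eps-A'$, and assume $r$ is bounded away from $0$. Let $1\le h\le\infty$ be such that $r_o$ is a function of $\tau=\tau_o^h$, and $(r_o,g_{oo'})$ is a function of $c=c^h_{oo'}$. Then, for both signs,
\begin{equation}\label{eq:Entropy}
\E\big[r_o\Var(x_o|\tau)\big]+d\,\vE\big[g_{o'o}\Var(x_o|c)\mp A'_{oo'}\Cov(x_o,x_{o'}|c)\big]\ge0 .
\end{equation}
\end{theorem}

For $h=\infty$ this says that the quadratic form $D'\mp A'$ is nonnegative on $x-\E[x|T,\sigma]$. It plays the role that the spectral theorem of \cite{BC19} plays for lifts.

\subsection{Two random walks}\label{sec:Walks}

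The Cauchy-Schwarz inequality gives $\E\sum_{|v|=\ell}\Gamma_{ov}\le d^{\ell/2}/\eps$, hence $\lambda_c\ge1$. To prove Theorem \ref{thm:Gap} we measure the loss in this inequality.

Take $D=D^*$, and fix $\eps>0$ and $s>d$. For each vertex $i$, define probability measures on $T$ by
\[
P_i(v)\propto\Gamma_{iv}^2,\qquad U_i(v)\propto s^{-\dist(i,v)}.
\]
For $j\sim i$, let $p_{ij}$ and $u_{ij}$ be the masses that $P_i$ and $U_i$ put behind $j$. Let $p_{ii}=P_i(i)$ and $u_{ii}=U_i(i)$.

By \eqref{eq:Product}, $P_o$ is the law of the endpoint of a non-backtracking walk started at $o$. On arriving at $j$ from $i$, the walk moves to $l\ne i$ with probability $p_{jl}/(1-p_{ji})$, where $l=j$ means that it stops. The same holds for $U_o$. The affinity of the two steps is
\[
\kappa_{ij}=\sum_{l\ne i}\sqrt{\frac{p_{jl}\,u_{jl}}{(1-p_{ji})(1-u_{ji})}}\le1 .
\]
For the path $o=v_0,\dots,v_\ell=v$, put $J(o,v)=\sum_{m=1}^\ell(1-\kappa_{v_{m-1}v_m})$.

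\begin{lemma}\label{lem:Hellinger}
Let $B_\ell(\gamma)$ be the $\bS_\ell$-probability that $\max(J(o,v),J(v,o))\le\gamma\ell$. If $B_\ell(\gamma)\le e^{-2\gamma'\ell}$ for all large $\ell$, then
\[
\limsup_{\ell\to\infty}\Big(\E\sum_{|v|=\ell}\Gamma_{ov}\Big)^{1/\ell}\le\sqrt s\;e^{-\min(\gamma,\gamma')} .
\]
\end{lemma}

\section{Other results and generalizations}\label{sec:Other}

\subsection{Robustness}

Changing one edge changes $\SDP(\Ac)$ by at most $2$. This gives the following extension of the robustness result in \cite{MS16}.

\begin{corollary}
Fix $d>1$ and $\lambda>\lambda_c(d)$. There is $\delta>0$ such that a threshold test on $\SDP(\Ac)$ succeeds with high probability, even if an adversary changes $\delta n$ edges.
\end{corollary}

\subsection{Small degree}

For $d\le2\log2$, the largest component has at most $n/2+o(n)$ vertices. The components can then be grouped into two nearly equal halves, so $\sV_+(d,\lambda)=d$ for all $\lambda$. Hence $\lambda_c(d)\ge\sqrt d$ for $1<d\le 2\log 2$. In this range the leading order of the SDP value never detects the partition.

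\subsection{Estimation}

Our threshold is the one for the SDP \emph{value}, as in \cite{MS16,FM17}. The prediction of \cite{JMR16} was phrased for the overlap between the optimizer and the labels, in the variant with the hard constraint $X\bone=0$. We do not prove a statement about that overlap.

\appendix

\section{Proofs of Theorem \ref{thm:Main} and Theorem \ref{thm:Threshold} (main theorems)}\label{app:Main}

We prove the three lemmas of Section \ref{sec:Strategy}, and then deduce the two theorems from Theorem \ref{thm:Entropy}. Call $F$ \emph{admissible} if it is an equivariant function of $(T,\sigma,z)$, with values in some $\reals^N$, such that $v^F_i=\E_z\|F_i\|^2$ is bounded. Write
\[
\cQ_D(F)=\E[D_ov_o^F]\mp\cE(F).
\]

\subsection{Three technical lemmas}

\begin{proof}[Proof of Lemma \ref{lem:Dual}]
As $F$ ranges over admissible fields of finite radius, the pairs $(v^F,\cE(F))$ form a convex cone: take direct sums. The set of vertex functions with $0\le D\le k+d$ is convex and weakly compact in $L^2$. Apply the minimax theorem to $\pm\cE(F)+\E[D_o(1-v_o^F)]$. This gives
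\begin{equation}\label{eq:Minimax}
\sup_F\big\{\pm\cE(F)-\E[(k_o+d)(v^F_o-1)_+]\big\}=\min\big\{\E D_o:\ 0\le D\le k+d,\ \cQ_D(F)\ge0\ \forall F\big\}.
\end{equation}

The left side is at least $\sL_\pm$. For the converse, divide $F_i$ by $c_i=\max(v_i^F,1)^{1/2}$. Each correlation $\E_z\<F_i,F_j\>$ changes by at most
\[
c_ic_j-1\le\tfrac12\big[(v^F_i-1)_++(v^F_j-1)_+\big].
\]
We use this for adjacent vertices, and for the roots of two independent trees. It shows that $\cE$ changes by at most the penalty in \eqref{eq:Minimax}. Then append the coordinate $(1-v_i^F)_+^{1/2}z_i$. The result is a local algorithm, and this last step does not change $\cE$. So both sides of \eqref{eq:Minimax} equal $\sL_\pm$.

Let $D$ attain the minimum. By conditioning on large marked balls, $\cQ_D(F)\ge0$ extends to all admissible $F$. This contains (F2).

For (F1), fix $R$ and $\Delta$. Consider $D\mp A_T$ restricted to the ball of radius $R$ around a vertex $v$. By Perron-Frobenius and bipartiteness, it has a unique unit ground state that is positive at $v$. Let $\phi^v$ be this state if its eigenvalue is negative and all degrees in the ball are at most $\Delta$. Otherwise let $\phi^v=0$. The field $F_i=\sum_vz_v\phi^v_i$ is admissible, and mass transport gives
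\[
0\le\cQ_D(F)=\E\<\phi^o,(D\mp A_T)\phi^o\>.
\]
Hence $\phi^o=0$ almost surely for all $R$ and $\Delta$, which is (F1).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:Marks}]
Condition on the tree and the environment. Let $F_i=\sum_IF_i^I$ be the Hoeffding decomposition in the marks, indexed by finite nonempty sets $I$ of sites. The function $\phi^I_i=\sum_{C\in I}\sum_{v\in C}\Gamma^\eps_{iv}$ is positive and finite, and $\sum_{j\sim i}\phi^I_j\le(D_i+\eps)\phi^I_i$. Also
\[
2|\<F^I_i,F^I_j\>|\le\|F^I_i\|^2\,\frac{\phi^I_j}{\phi^I_i}+\|F^I_j\|^2\,\frac{\phi^I_i}{\phi^I_j}.
\]
Average over the marks, sum over $I$, and use the symmetry of $\vE$. This gives $|\cE(F)|\le\E[(D_o+\eps)\|F_o\|^2]$. Let $\eps\downarrow0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:Hellinger}]
Consider the walk whose step probabilities are the normalized geometric means of those of the two walks. It stops at $v$ with probability at least $\sqrt{P_o(v)U_o(v)}\,e^{J(o,v)}$, so these numbers sum to at most $1$. For $|v|=\ell$ we have
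\[
\Gamma_{ov}\le\eps^{-1}\sqrt{P_o(v)U_o(v)}\;s^{\ell/2}\Big(\sum_ws^{-|w|}\Big)^{1/2}.
\]
So the vertices with $J(o,v)>\gamma\ell$ contribute at most $\eps^{-1}(1-d/s)^{-1/2}s^{\ell/2}e^{-\gamma\ell}$ to $\E\sum_{|v|=\ell}\Gamma_{ov}$. By mass transport, the same holds for those with $J(v,o)>\gamma\ell$. By Cauchy-Schwarz, the remaining vertices contribute at most $\eps^{-1}(d^\ell B_\ell(\gamma))^{1/2}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:Main}}

Almost surely, $(G_n,\sigma)$ converges locally to $(T,\sigma)$, and its average degree converges to $d$.

\emph{Lower bound.} Run a local algorithm $F$ on $G_n$, with a fixed unit vector as output wherever the ball is not a tree. All but $o(n^2)$ pairs of vertices have disjoint balls. Hence $\<\Ac,X\>/n\to\cE(F)$, and $\liminf\SDP(\pm\Ac)/n\ge\sL_\pm$.

\emph{Upper bound.} Let $\OPT_N(M)$ be the SDP value with the extra constraint ${\rm rank}(X)\le N$. The Grothendieck-type inequality \cite[Theorem 4]{MS16} states that
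\[
\OPT_N(M)\ge\alpha_N\SDP(M)-(1-\alpha_N)\SDP(-M),
\]
for universal constants $\alpha_N<1$ that tend to $1$. Since $\SDP(\pm\Ac)=O(n)$, it suffices to bound $\OPT_N(\pm\Ac)/n$ for each fixed $N$.

Choose optimal unit vectors $x^{(n)}_i\in\reals^N$. Along a subsequence that realizes the $\limsup$, they converge to a limit process $x$, and the value converges to $\pm\cE(x)$. Let $D$ be $\pm$-feasible. For each coordinate of $x$, write
\[
x=f+\bar x,\qquad f_o=\E[x_o|T,\sigma,o].
\]
By the definition and the symmetry of $\vE$, the conditional means of $x_o$ and $x_{o'}$ given $c^\infty_{oo'}$ are $f_o$ and $f_{o'}$. Therefore
\[
\E[D_ox_o^2]\mp\cE(x)=\big(\E[D_of_o^2]\mp\cE(f)\big)+\big(\E[D_o\bar x_o^2]\mp\cE(\bar x)\big).
\]
The first bracket is nonnegative by (F2). For the second, apply Theorem \ref{thm:Entropy} with
\[
h=\infty,\qquad S=\{i:k_i\le\Delta,\ D_i\le\Delta\},\qquad D'=D\,1_S+1/\Delta.
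\]
By \eqref{eq:Schur}, inequality \eqref{eq:Entropy} reads $\E[D'_o\bar x_o^2]\ge\pm\E\sum_jA'_{oj}\bar x_o\bar x_j$. Letting $\Delta\to\infty$ shows that the second bracket is nonnegative. Summing over coordinates gives $\pm\cE(x)\le\E D_o$.

We have shown $\sL_\pm\le\liminf\le\limsup\le\sV_\pm$. Lemma \ref{lem:Dual} gives $\sV_\pm\le\sL_\pm$, so all four agree.

\emph{Uniqueness.} Let $D$ be any minimizer. Split an admissible $F$ into $\E_zF$ and $F-\E_zF$. By (F2) and Lemma \ref{lem:Marks}, with the vertices as sites, $\cQ_D(F)\ge0$.

Let $F^m$ be any sequence of local algorithms with $\pm\cE(F^m)\to\sL_\pm$. Then $\cQ_D(F^m)\to0$. By Cauchy-Schwarz, the associated bilinear form satisfies
\begin{equation}\label{eq:Slack}
\cQ_D(F^m,F')\to0\quad\text{uniformly over $F'$ with }v^{F'}\le1 .
\end{equation}
Take $F'=\phi F^m$, where $\phi$ is a vertex function with $|\phi|\le1$. This gives
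\begin{equation}\label{eq:Dlim}
D_o=\pm\lim_{m\to\infty}\E_z\Big\<F^m_o,\ \sum_{j\sim o}F^m_j-d\,\E F^m_o\Big\>\quad\text{in }L^1,
\end{equation}
which determines $D$.

For $\lambda=0$, all these arguments, and Appendix \ref{app:Entropy}, apply verbatim without labels. \qed

\subsection{Proof of Theorem \ref{thm:Threshold}}

An algorithm that ignores the labels has the same value for every $\lambda$. Hence $\sV_+(d,\lambda)\ge\sV_+(d,0)$.

\emph{Suppose $\lambda<\lambda_c$, that is, $\theta\rho<1$.} We show that $D^*$ satisfies (F2) on the labelled tree, which gives equality.

Generate the labels by a bond percolation $\omega$ of parameter $\theta$, giving the clusters i.i.d.\ uniform signs. Split a bounded vertex function as
\[
f=\E[f|T]+\big(\E[f|T,\omega]-\E[f|T]\big)+\big(f-\E[f|T,\omega]\big).
\]
The form $\E[D_o^*f_o^2]-\cE(f)$ is additive over these three parts. It is nonnegative on the first part, by (F2) for the unlabelled tree. It is nonnegative on the second, by Lemma \ref{lem:Marks} with the edges as sites.

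For the third part we use Lemma \ref{lem:Marks} with the clusters as sites. The cluster $C_o$ of the root satisfies
\begin{equation}\label{eq:Susc}
\E\sum_{v\in C_o}\Gamma^\eps_{ov}=\sum_{\ell\ge0}\theta^\ell\;\E\sum_{|v|=\ell}\Gamma^\eps_{ov},
\end{equation}
and this is finite. So, almost surely, $\sum_{v\in C}\Gamma^\eps_{iv}<\infty$ whenever $i\in C$. Finiteness extends to all $i$, because $\Gamma^\eps_{jv}\le(D_i^*+\eps)\Gamma^\eps_{iv}$ for $j\sim i$. Thus the lemma applies.

The case $\lambda=\lambda_c$ follows by continuity. Indeed, changing $a$ and $b$ by $\delta$ changes $O(\delta n)$ edges, so $\sV_+$ is Lipschitz in $\lambda$.

\emph{Conversely, suppose $\sV_+(d,\lambda)=\sV_+(d,0)$.} Then a maximizing sequence of label-free algorithms is also maximizing at $\lambda$. By \eqref{eq:Dlim}, the minimizer at $\lambda$ is $D^*$. So $D^*$ satisfies (F2) on the labelled tree.

Let $\Lambda=D^*+\eps$. Let $\Pi$ be the projection onto vertices of degree at most $\Delta$, and let $A'=\Pi A_T\Pi$. Define
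\[
f=\sum_{m=0}^N\Lambda^{-1}(A'\Lambda^{-1})^m\,\Pi\sigma .
\]
This is a bounded vertex function with $\E f_o=0$, and
\[
(\Lambda-A')f=\Pi\sigma-(A'\Lambda^{-1})^{N+1}\Pi\sigma.
\]
All matrices on the right have nonnegative entries, as do those defining $f$, and $\E[\sigma_u\sigma_v|T]=\theta^{\dist(u,v)}\ge0$. Hence (F2) gives
\[
\eps\,\E f_o^2\le\E\big[f_o\,((\Lambda-A')f)_o\big]\le\E[f_o\sigma_o]\le(\E f_o^2)^{1/2}.
\]
It follows that $\E[f_o\sigma_o]\le1/\eps$. As $N,\Delta\to\infty$, the left side increases to the series in \eqref{eq:Susc}. That series is therefore finite for all $\eps$, so $\theta\rho\le1$. \qed

\section{Proof of Theorem \ref{thm:Entropy} (entropy inequality)}\label{app:Entropy}

We bound the expected volume of a set of real fields on $G_n$, and compare it with the entropy of a Gaussian field shifted by $\sqrt\delta\,x^{(n)}$.

\subsection{A first moment bound}

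Fix the labels. We replace $G_n$ by a multigraph with $M\sim{\rm Poisson}(nd/2)$ edges $(u_e,v_e)$. These are i.i.d.\ ordered pairs, equal to $(u,v)$ with probability $(1+\theta\sigma_u\sigma_v)/n^2$. The two models can be coupled to differ in $o(n)$ edges almost surely, which does not affect limit processes.

The orientations of the listed edges are fair coin flips, independent of the unoriented graphs and so of $x^{(n)}$. By Hoeffding's inequality, almost surely, local statistics seen from the listed edges have the same limits as those seen from all directed edges.

Fix a finite $h\ge1$, and let $E_c$ be the set of listed edges of colour $c$. Permute the heads $v_e$ within each $E_c$. Every half-edge is then matched to a half-edge that used to send the same messages $m^0,\dots,m^h$ as its old partner. By induction on the order, none of these messages changes. So all colours and types are preserved. The probability of the list is preserved too, since colours determine the labels of the endpoints. Hence, given $M$, the colours and the types, the law of the list is invariant under these permutations.

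A \emph{test} consists of the following data, all with rational parameters:
\begin{itemize}
\item a depth $h$, and Gaussian densities $\varphi_\tau$ indexed by types, all but finitely many of them standard;
\item a finite set $\mathcal C$ of colours, and a partition $\mathcal A$ of $\reals$ into finitely many intervals;
\item functions $\phi_c:\reals^2\to\reals$ for $c\in\mathcal C$, constant on products of these intervals.
\end{itemize}
For $y\in\reals^n$, define
\[
L(y)=\prod_i\varphi_{\tau_i}(y_i)\prod_{c\in\mathcal C}\prod_{e\in E_c}\frac{e^{\phi_c(y_{u_e},y_{v_e})}}{N_c(y)},\qquad
N_c(y)=\frac1{|E_c|^2}\sum_{e,e'\in E_c}e^{\phi_c(y_{u_e},y_{v_{e'}})} .
\]
The permutations above do not change $N_c$.

Draw $|E_c|$ i.i.d.\ pairs of intervals from the product of the empirical laws of the tails and of the heads in $E_c$. The product of $e^{\phi_c}$ over these pairs has mean $N_c^{|E_c|}$. The sample reproduces both empirical laws with probability at least $(M+1)^{-2|\mathcal A|}$. On that event it is a uniform matching of tails to heads. So the average of $L(y)$ over the permutations is at most $(M+1)^{2|\mathcal A||\mathcal C|}\prod_i\varphi_{\tau_i}(y_i)$.

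It follows that $\E\int L(y)\,dy\le n^{O(1)}$. There are countably many tests. By Borel-Cantelli, almost surely,
\begin{equation}\label{eq:First}
\limsup_{n\to\infty}\frac1n\log\int L(y)\,dy\le0\quad\text{for every test.}
\end{equation}
From now on, the graph sequence and a subsequence converging to $(T,\sigma,x)$ are fixed.

\subsection{A Gaussian field}

Let $H=D'\mp A'$. It is bounded and positive semidefinite. With $r,t$ computed at $\eps>0$, we claim that
\begin{equation}\label{eq:Bethe}
\E\,[\log(H+\eps)]_{oo}=\E\log r_o-\frac d2\,\vE\log(1-t_{oo'}^2).
\end{equation}
Both sides are $\log\eps+o(1)$ as $\eps\to\infty$. Let a dot denote the derivative in $\eps$. By \eqref{eq:Schur}, $\dot r_o=1-\sum_j\dot g_{jo}$, and $g_{oj}/(1-t_{oj}^2)=1/r_o$ on the edges of the forest. So the derivative of the right side is
\[
\E\Big[\frac{1-\sum_j\dot g_{jo}}{r_o}+\sum_j\frac{g_{oj}\,\dot g_{jo}}{1-t_{oj}^2}\Big]=\E\frac1{r_o}.
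\]
This is also the derivative of the left side, which proves \eqref{eq:Bethe}.

Replace the diagonal entries of $H$ by their conditional means given $\tau^R$, and the edge entries by their conditional means given $c^R$. This local rule defines a symmetric matrix $H_{n,R}$ on the multigraph, with norm bounded uniformly in $n$ and $R$. Let
\[
\Sigma_n=\psi(H_{n,R}),\qquad \psi(u)=1/(u_++\eps).
\]
Approximate $\psi$ and $\log\psi$ uniformly by polynomials, and let $n\to\infty$ and then $R\to\infty$. The entries of $\Sigma_n$ on vertices and edges converge, jointly with the marked graph, to those of $(H+\eps)^{-1}$. Also $-n^{-1}\log\det\Sigma_n$ converges to \eqref{eq:Bethe}.

Fix $\delta>0$ and a test, and let $y\sim{\sf N}(\sqrt\delta\,x^{(n)},\Sigma_n)$. Jensen's inequality gives
\[
\E_y\log L(y)+\tfrac12\log\det(2\pi e\,\Sigma_n)\le\log\int L,\qquad \E_y\log N_c\le\log\E_yN_c.
\]
We have $\sum_{i,j}(\Sigma_n)_{ij}^2\le n/\eps^2$, and the endpoints of edges in $E_c$ have bounded degree. So, for all but $o(n^2)$ pairs $e,e'\in E_c$, the variables $y_{u_e}$ and $y_{v_{e'}}$ are asymptotically independent.

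Now let $n\to\infty$, then $R\to\infty$, then $\eps\downarrow0$. The last limit is justified by bounded convergence, because $r_o$ and $1-t_{oo'}^2$ stay bounded away from $0$. In the limit $y=Z+\sqrt\delta\,x$. Given $(T,\sigma,x)$, the variable $Z_o$ is centered Gaussian with variance $1/r_o$. The pair $(Z_o,Z_{o'})$ is centered Gaussian with inverse covariance
\begin{equation}\label{eq:Block}
\begin{pmatrix}r_o+g_{o'o}&\mp A'_{oo'}\\ \mp A'_{oo'}&r_{o'}+g_{oo'}\end{pmatrix}.
\end{equation}
Its mutual information is $-\frac12\log(1-t_{oo'}^2)$.

Let $\nu_c$ be the law of $(y_o,y_{o'})$ given the colour $c$, with marginals $\nu_c^1,\nu_c^2$. Let $w_c$ be the $\vE$-probability of $c$. Then \eqref{eq:First} gives
\[
\E\log\varphi_\tau(y_o)+\frac d2\sum_{c\in\mathcal C}w_c\Big[\int\phi_c\,d\nu_c-\log\int e^{\phi_c}d\nu_c^1d\nu_c^2\Big]+\frac12\E\log\frac{2\pi e}{r_o}+\frac d4\vE\log(1-t_{oo'}^2)\le0 .
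\]
Optimize over tests of depth $h$, using the Donsker-Varadhan formula for the bracket. We obtain
\begin{equation}\label{eq:Info}
\frac12\,\E\log\big(r_o\Var(y_o|\tau)\big)\ge\frac d2\Big[I(y_o;y_{o'}|c)+\frac12\,\vE\log(1-t_{oo'}^2)\Big].
\end{equation}
This holds for every finite $h\ge1$. It extends to $h=\infty$ by martingale convergence, lower semicontinuity of mutual information, and Fatou's lemma.

\subsection{Differentiation}

Take $h$ as in the theorem. Then $Z_o$ is independent of $x_o$ given $\tau$, and $(Z_o,Z_{o'})$ is independent of $(x_o,x_{o'})$ given $c$. So the left side of \eqref{eq:Info} is at most $\frac\delta2\E[r_o\Var(x_o|\tau)]$.

We use the following fact from \cite{GSV05}. Let $\xi$ be a bounded random vector, independent of $Z\sim{\sf N}(0,\Sigma)$. Then the differential entropy of $Z+\sqrt\delta\,\xi$ exceeds that of $Z$ by an amount between $0$ and $\frac\delta2{\rm Tr}(\Sigma^{-1}\Cov\,\xi)$, and the upper bound is attained up to $o(\delta)$ as $\delta\downarrow0$.

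Apply this, given $c$, to the three entropies that make up $I(y_o;y_{o'}|c)$. By \eqref{eq:Block}, symmetry and dominated convergence, the bracket in \eqref{eq:Info} equals
\[
-\delta\,\vE\big[g_{o'o}\Var(x_o|c)\mp A'_{oo'}\Cov(x_o,x_{o'}|c)\big]+o(\delta).
\]
Divide \eqref{eq:Info} by $\delta/2$ and let $\delta\downarrow0$. This gives \eqref{eq:Entropy}. \qed

\section{Proof of Theorem \ref{thm:Large} (large degree)}\label{app:Large}

Here $\lambda=0$, the labels are omitted, and $d$ is large. Let $K_i=k_i-1$. Under $\vE$, the variables $K_o,K_{o'}$ are independent ${\rm Poisson}(d)$.

Call $i$ \emph{good} if $|K_i-d|\le d^{2/3}$, and call an edge good if both its ends are good. A vertex is bad with probability $O(d^{-\infty})$. Let $\xi_i=(K_i-d)/\sqrt d$ for good $i$, and $\xi_i=0$ otherwise. We write $O_*(u)$ for a random variable whose $L^p$ norm is $O(u)$ for each fixed $p$. Given edge weights $t$, define
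\[
\zeta_{ij}=\log t_{ij}+\tfrac14\log(K_iK_j)\ \text{ on good edges},\qquad \zeta_{ij}=0\ \text{ otherwise}.
\]

\subsection{A lower bound}

Let $q_{ij}>0$ be an edge function with $\sum_{j\sim i}q_{ij}=1$ at every non-isolated vertex. Put
\[
\cP(q)=2d\,\vE\sqrt{q_{oo'}(1-q_{o'o})}.
\]
Let $D$ satisfy (F1). By \eqref{eq:Schur} and the symmetry of $\vE$,
\[
d\,\vE\Big[\frac{q_{oo'}}{g_{oo'}}+g_{oo'}(1-q_{o'o})\Big]=d\,\vE[q_{oo'}r_o+g_{o'o}]=\E[D_o+\eps;\,k_o>0].
\]
Therefore
\begin{equation}\label{eq:GapId}
\E[D_o+\eps;\,k_o>0]-\cP(q)=d\,\vE\Big(\sqrt{q_{oo'}/g_{oo'}}-\sqrt{g_{oo'}(1-q_{o'o})}\Big)^2 .
\end{equation}
In particular $\sV_\pm(d,0)\ge\cP(q)$. We use two kernels:
\[
q^0_{ij}=\frac1{k_i},\qquad q^1_{ij}=\frac1{k_i}\Big(1+2d^{-3/2}\Big(\xi_j-\frac1{k_i}\sum_{l\sim i}\xi_l\Big)\Big).
\]
On a good edge, let $g^q_{ij}=\sqrt{q_{ij}/(1-q_{ji})}$. For these two kernels, the square in \eqref{eq:GapId} is comparable to $d^{-1/2}\sinh^2(\frac12\log(g/g^q))$. Taylor expansion on good edges gives
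\begin{equation}\label{eq:gq}
\log g^{q^1}_{ij}=-\tfrac12\log K_i+\tfrac12(\xi_i+\xi_j)d^{-3/2}+O_*(d^{-2}),\qquad \log g^{q^0}_{ij}=\log g^{q^1}_{ij}+O_*(d^{-3/2}).
\end{equation}

\subsection{A dual witness}

Let $C_0$ be a large constant, and take $d$ large in terms of $C_0$. Set $r_i=(1-d^{-1}+C_0d^{-2})\sqrt{K_i}$ at good vertices, and $r_i=\sqrt d$ at bad ones. On good edges, define $t_{ij}\in(0,1)$ and $g_{ij}$ by
\[
t_{ij}^{-1}-t_{ij}=\sqrt{r_ir_j},\qquad g_{ij}=(1-t_{ij}^2)/r_i.
\]
On the other edges let $g=t=0$. Put $\widehat D_i=r_i+\sum_{j\sim i}g_{ji}\le3\sqrt d$. Then \eqref{eq:Schur} holds with $\eps=0$ on the forest of good edges, whose adjacency matrix we denote by $A'$.

On good edges we have $\log g_{ij}=-\frac12\log K_i+\zeta_{ij}$, and
\begin{align}
\zeta_{ij}&=\log(1-t_{ij}^2)-\log(1-d^{-1}+C_0d^{-2})\notag\\
&=\tfrac12(\xi_i+\xi_j)d^{-3/2}-C_0d^{-2}+O\big((1+\xi_i^2+\xi_j^2)d^{-2}\big).\label{eq:zetaW}
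\end{align}
The constant in the error term does not depend on $C_0$.

\begin{lemma}\label{lem:Witness}
Let $x$ be a limit process, or a square integrable vertex function, that vanishes at bad vertices. Then $|\cE(x)|\le\E[\widehat D_ox_o^2]$.
\end{lemma}

\begin{proof}
Bounded vertex functions of finite radius are multiples of limit processes, and they are dense. So it suffices to treat limit processes.

We first check the hypotheses of Theorem \ref{thm:Entropy}. Root a component of the good forest at $w$, and let $i^-$ be the parent of $i$. On this component,
\[
\<\phi,(\widehat D-A')\phi\>=r_w\phi_w^2+\sum_{i\ne w}g_{ii^-}^{-1}(\phi_i-g_{ii^-}\phi_{i^-})^2\ge0.
\]
The function $\Sigma_{ov}=(r_or_v)^{-1/2}\prod_{e\in[o,v]}t_e$ solves $(\widehat D-A')\Sigma_{o\cdot}=\delta_o$. Compute $\E\sum_{|v|=\ell}\Sigma_{ov}^2$ under $\bS_\ell$, using \eqref{eq:zetaW}. Each interior vertex contributes a factor at most
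\[
\vE\exp\big(2\xi_od^{-3/2}-2C_0d^{-2}+C(1+\xi_o^2)d^{-2}\big),
\]
which is less than $1$ if $C_0$ is large. So almost surely every row of $\Sigma$ is in $\ell^2$. Hence $\widehat D-A'$ has dense range and trivial kernel, and $(\widehat D+\eps-A')^{-1}\to\Sigma$ entrywise as $\eps\downarrow0$.

Thus Theorem \ref{thm:Entropy} applies with our $r,g$ and with $h=1$. Here $c=(K_o,K_{o'})$, and $\tau$ is the multiset $\{K_j:j\sim o\}$. Let $\mu=\vE[x_o|c]$ and $\mu'=\vE[x_{o'}|c]$. Subtracting \eqref{eq:Entropy}, we get
\begin{equation}\label{eq:Reduced}
\E[\widehat D_ox_o^2]\mp\cE(x)\ge\E\big[r_o\,\E(x_o|\tau)^2\big]+d\,\vE[g_{o'o}\mu^2]\mp d\big(\vE[\mu\mu']-(\E x_o)^2\big).
\end{equation}
Write $\mu=f(K_o)+\chi(K_o,K_{o'})$, where $f(K_o)=\E[x_o|K_o]$ and $\vE[\chi|K_o]=0$. Put
\[
m=\vE f(K_o),\qquad v^2=\vE(f(K_o)-m)^2,\qquad w^2=d\,\vE\chi^2,\qquad N=m^2+v^2+w^2.
\]
Below, $o(N)$ refers to $d\to\infty$, uniformly in $x$.

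Given $K_o$, the variable $Y=\sum_{j\sim o}\chi(K_o,K_j)$ is centered and $\tau$-measurable. It satisfies
\[
\E[x_oY|K_o]=\E[Y^2|K_o]=k_o\,\vE[\chi^2|K_o].
\]
By Bessel's inequality, the first term on the right of \eqref{eq:Reduced} is at least $\sqrt d\,(N-o(N))$. The second term is $\sqrt d\,(m^2+v^2+o(N))$.

For the third term, independence of $K_o$ and $K_{o'}$ gives
\[
d\,|\vE[\mu\mu']-m^2|\le2\sqrt d\,vw+w^2.
\]
Also $m-\E x_o=\vE[f(K_o)(1-d/k_o)]$. The variable $1-d/k_o$ has mean $e^{-d}$ and $L^2$ norm $(1+o(1))d^{-1/2}$. Hence
\[
d\,|m^2-(\E x_o)^2|\le\sqrt d\,(2|m|v+o(N)).
\]
Altogether, the right side of \eqref{eq:Reduced} is at least
\[
\sqrt d\,\big[m^2+(|m|-v)^2+(v-w)^2-o(N)\big].
\]
The quadratic form in $(|m|,v,w)$ is positive definite, so this is nonnegative for large $d$.
\end{proof}

\subsection{Conclusion}

Let $x$ be a limit of optimal unit vectors, as in the proof of Theorem \ref{thm:Main}. Setting $x$ to zero at bad vertices changes $\cE(x)$ by $O(d^{-\infty})$. Lemma \ref{lem:Witness} therefore gives $\sV_\pm(d,0)\le\E\widehat D_o+O(d^{-\infty})$.

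Identity \eqref{eq:GapId} holds for $\widehat D$, with $\eps=0$ and the expectation on the right restricted to good edges, up to an error $O(d^{-\infty})$. Comparing \eqref{eq:gq} with \eqref{eq:zetaW}, we obtain
\begin{equation}\label{eq:TwoGaps}
0\le\sV_\pm(d,0)-\cP(q^0)\le Cd^{-5/2},\qquad 0\le\sV_\pm(d,0)-\cP(q^1)\le Cd^{-7/2}.
\end{equation}
Finally, for $K\sim{\rm Poisson}(d)$,
\[
\cP(q^0)=2\,\E\sqrt K\;\E\sqrt{1-\tfrac1{K+1}}=2\sqrt d\Big(1-\frac1{8d}-\frac7{128d^2}+O(d^{-3})\Big)\Big(1-\frac1{2d}-\frac1{8d^2}+O(d^{-3})\Big).
\]
This proves Theorem \ref{thm:Large}. \qed

\medskip

The second bound in \eqref{eq:TwoGaps} also locates the true minimizer.

\begin{lemma}\label{lem:Zeta}
For $D=D^*$ and $0<\eps\le d^{-4}$, we have $\|\zeta\|_2\le Cd^{-3/2}$ and $|\vE\zeta|\le Cd^{-2}$.
\end{lemma}

\begin{proof}
By \eqref{eq:GapId} and \eqref{eq:TwoGaps}, the $L^2$ norm of $\log(g/g^{q^1})$ on good edges is $O(d^{-2})$. By \eqref{eq:gq}, it follows that $\|\zeta_{oo'}-\frac12(\xi_o+\xi_{o'})d^{-3/2}\|_2\le Cd^{-2}$.
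\end{proof}

\section{Proof of Theorem \ref{thm:Gap}.$(a)$ (strict suboptimality)}

In this appendix $d>1$ is fixed and $D=D^*$. Constants may depend on $d$, but not on $\eps$ or $s$. We find a finite pattern on which the two walks of Section \ref{sec:Walks} must disagree, and show that typical paths contain it often.

\subsection{A pattern}

A \emph{pattern} describes a segment $w_0,\dots,w_Q$ in the interior of a path. Each $w_m$ is declared to be of one of two kinds. Either it is a \emph{fork}, that is, a vertex of degree $3$. Or its neighbours off the path are a prescribed number of leaves. Write
\[
\Theta(w,w')=\frac{\Gamma_{ww'}^2}{\Gamma_{ww}\Gamma_{w'w'}}=\prod_{e\in[w,w']}t_e^2 .
\]

\begin{lemma}\label{lem:Pattern}
There are a pattern and a constant $c_0>0$ with the following property for all small $\eps$. Almost surely, every occurrence of the pattern contains forks $w\neq w'$ such that
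\[
\big|\log\big(d^{\dist(w,w')}\,\Theta(w,w')\big)\big|\ge c_0.
\]
\end{lemma}

\begin{proof}
Take a label-free maximizing sequence $F^m$ along which $d\,\|\E F_o^m\|$ converges to some $\eta\ge0$.

\emph{Case $\eta=0$.} By \eqref{eq:Dlim}, $D_i\le k_i$. Take two forks $w,w'$ at distance $R$, joined by vertices of degree $2$. The ratio $\Gamma_{ww'}/\Gamma_{w'w'}$ is a sum over walks from $w$, stopped on reaching $w'$. Keep only the walks that stay on the segment and do not return to $w$, and replace $D_i$ by $k_i$. As $\eps\downarrow0$, this lower bound tends to the gambler's ruin probability $1/(3R)$. So $\Theta(w,w')\ge(4R)^{-2}$ for small $\eps$. This exceeds $2d^{-R}$ if $R$ is large.

\emph{Case $\eta>0$.} Let $e_m=-\E F_o^m/\|\E F_o^m\|$. In \eqref{eq:Slack}, take $F'=\phi\,e_m$ with $\phi$ a bounded vertex function. Any weak-$*$ limit $f$ of $\E_z\<F^m,e_m\>$ then satisfies
\[
|f|\le1,\qquad (D-A_T)f=\eta .
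\]
Take the pattern $w_0,\dots,w_4$ in which $i=w_2$ carries $L$ leaves and the other four vertices are forks. At each of these leaves $l$, we have $D_lf_l=f_i+\eta$ and $0<D_l\le1+d$. Substituting in the equation at $i$ gives
\[
\widetilde D f_i=f_{w_1}+f_{w_3}+\eta+\eta\sum_lD_l^{-1},\qquad \widetilde D:=D_i-\sum_lD_l^{-1}.
\]
By (F1), $\widetilde D\ge0$. Hence $\widetilde D\ge\eta L/(1+d)-2$.

If $t^2>d^{-1/2}$ on the edge $w_0w_1$ or on the edge $w_3w_4$, then that pair of forks works. Otherwise, use \eqref{eq:Schur} and the bound $r\le d+4$ at forks. They give $r_{w_1},r_{w_3}\ge c$, so $g_{w_1i},g_{w_3i}\le1/c$. Then, for large $L$,
\[
\Theta(w_1,w_3)\le g_{w_1i}\,g_{iw_1}\le\frac{1/c}{\widetilde D-1/c}<\frac1{2d^2}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:Gap}.$(a)$}

For a rooted tree $T'$, let
\begin{equation}\label{eq:W}
W(T')=(1-d/s)\sum_{v\in T'}s^{-|v|}.
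\end{equation}
For a Galton-Watson tree, $W$ is a weighted average of the generation sizes divided by their means. So $\E W=1$ and $\E W^2\le d/(d-1)$. By Paley-Zygmund, $W\ge1/2$ with probability bounded below, uniformly in $s\in(d,d+1]$.

Under $\bS_\ell$, cut $v_1,\dots,v_{\ell-1}$ into blocks of $Q+1$ vertices. Call the block starting at $v_{m_0}$ \emph{usable} if
\begin{itemize}
\item[$(i)$] it forms the pattern, and the side branch at each fork has $W\ge1/2$;
\item[$(ii)$] $\sum_md^{-|m-m_0|}W(T_m)\le M$.
\end{itemize}
The events $(i)$ are independent, with probability bounded below. If $(ii)$ fails, then $W(T_m)>M'd^{|m-m_0|/2}$ for some $m$, where $M'=M/\sum_{j\in\mathbb Z}d^{-|j|/2}$. Let $N_m$ count the integers $m_0$ for which this inequality holds. The $N_m$ are i.i.d., and $N_m>2j$ has probability at most $d^{-j/2}/M'$. Fix $M$ large. By Chernoff bounds, for large $\ell$ there are at least $c_1\ell$ usable blocks, except with probability $e^{-c_1\ell}$.

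Consider a usable block, and forks $w,w'$ given by Lemma \ref{lem:Pattern}, with $w$ before $w'$. For a walk that arrives at $w$ along the path in the forward direction, form the ratio
\[
\frac{\text{probability of entering the side branch at }w'}{\text{probability of entering the side branch at }w}.
\]
For a walk that arrives at $w'$ in the backward direction, form the same ratio with $w$ and $w'$ exchanged. By \eqref{eq:Product}, the masses of the side branches cancel in the product of the two ratios. The product equals $\Theta(w,w')^2$ for the $P$-walk, and $s^{-2\dist(w,w')}$ for the $U$-walk. For $s$ close to $d$, the logarithms of these two products differ by at least $c_0$.

By $(i)$ and $(ii)$, the four probabilities for the $U$-walk are bounded below. Suppose that $1-\kappa\le\delta$ for every step taken from a vertex of the block, in both directions. Then each pair of step laws is within $\sqrt{2\delta}$ in total variation. So the four probabilities for the two walks differ by at most $(Q+1)\sqrt{2\delta}$. For a small constant $\delta$, this is a contradiction.

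Hence each usable block contributes at least $\delta$ to $J(o,v)+J(v,o)$, and $B_\ell(c_1\delta/3)\le e^{-c_1\ell}$. Apply Lemma \ref{lem:Hellinger} and let $s\downarrow d$. Since $\Gamma^\eps$ decreases in $\eps$, only small $\eps$ matter in \eqref{eq:rho}. We conclude that $\rho\le\sqrt d\,e^{-c}$. \qed

\section{Proof of Theorem \ref{thm:Gap}.$(b)$ (expansion of the threshold)}

We use the notation of Appendix \ref{app:Large}, with $D=D^*$ and $0<\eps\le d^{-4}$. All constants are absolute. We must show that $\rho=\sqrt d\,(1-\frac1{8d}+O(d^{-2}))$.

\subsection{Lower bound on $\rho$}

Give a path $v_0,\dots,v_\ell$ the weight $\omega=\prod_{m=1}^{\ell-1}K_{v_m}^{-1/2}$ if all its vertices are good, and $\omega=0$ otherwise. Since $r\le3d$ at good vertices, \eqref{eq:Product} gives
\[
\Gamma_{ov}\ge d^{-2}\,\omega\,\exp\Big(\sum_{e\in[o,v]}\zeta_e\Big).
\]
Let
\[
\rho_0=\vE[\sqrt{K_o};\,o\text{ good}]=\sqrt d\,\big(1-\tfrac1{8d}+O(d^{-2})\big).
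\]
The expected total weight of the paths of length $\ell$ from $o$ is a constant multiple of $\rho_0^{\ell}$, the constant depending only on $d$.

Consider a Galton-Watson tree whose root has $K$ children. Let $M_0$ be the indicator that $K$ is good, normalized to have mean $1$. Let
\[
M_{j+1}=1_{\{K\text{ good}\}}\,\rho_0^{-1}K^{-1/2}\sum_{l\le K}M_j^{(l)},
\]
where $M_j^{(l)}$ refers to the subtree of the $l$-th child. Then $\E M_j=1$ and $\E M_{j+1}^2\le\rho_0^{-2}(d+\Var M_j)$. By induction, $\Var M_j\le C/d$.

Normalize the weighted measure on pairs (tree, path). By mass transport, the tree seen from the $m$-th edge has density $M_{m-1}M'_{\ell-m}$ with respect to $\vE$. The two factors refer to the two independent sides of the edge. By Lemma \ref{lem:Zeta}, the mean of $\zeta$ on that edge is
\[
\vE\zeta+O(d^{-1/2}\|\zeta\|_2)=O(d^{-2}).
\]
Jensen's inequality now gives $\rho\ge\rho_0\,e^{-C/d^2}$.

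\subsection{Two technical lemmas}

From now on $s=d+1/d$.

\begin{lemma}\label{lem:Kappa}
Let $\pi\ge0$ be an edge function with $\vE\pi=1$ and $\|\sqrt\pi-1\|_2^2\le C_1/d$. Then
\[
\vE[\pi\,(1-\kappa_{o'o})]\ge\frac1{8d}-\frac{C_2}{d^2},
\]
where $C_2$ depends only on $C_1$.
\end{lemma}

\begin{proof}
For good $i$ and $j\sim i$, let $\alpha_{ij}=\sqrt{k_ip_{ij}}-1$ and $\beta_{ij}=\sqrt{k_iu_{ij}}-1$. For bad $i$, let both be $0$. Unindexed symbols refer to the edge $oo'$.

\emph{The $U$-walk.} Let $W_{ij}$ be the quantity \eqref{eq:W} for the tree behind $j$. Then
\[
u_{ij}=\frac{W_{ij}}{s-d+\sum_{l\sim i}W_{il}},\qquad W_{ij}=1-\frac ds+\frac1s\sum_{l\sim j,\ l\ne i}W_{jl}.
\]
The last sum is compound Poisson. So the cumulant of $W$ of order $p\ge2$ equals $ds^{-p}\E W^p$, which is $O(d^{1-p})$ by induction on $p$. Using also Rosenthal's inequality,
\[
\Var W=d^{-1}+O(d^{-2}),\qquad W=1+\xi_{o'}/\sqrt d+O_*(1/d),\qquad \av_o(W)=1+O_*(1/d).
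\]
By Taylor expansion,
\[
\beta=\tfrac12(W-1)-\tfrac18(W-1)^2-\tfrac12(\av_o(W)-1)+O_*(d^{-3/2}).
\]
Both $\vE(W-1)^3$ and $\vE[(W-1)(\av_o(W)-1)]$ are $O(d^{-2})$. Hence
\begin{equation}\label{eq:beta}
\beta=\frac{\xi_{o'}}{2\sqrt d}+O_*(1/d),\qquad \vE\beta^2=\frac1{4d}+O(d^{-2}),\qquad 4d\,\av_o(\beta^2)=1+O_*(d^{-1/2}).
\end{equation}

\emph{The $P$-walk.} Let $S_i=\sum_v\Gamma_{iv}^2$. By \eqref{eq:Product}, $p_{ij}S_i=g_{ij}^2(1-p_{ji})S_j$. Put $\Upsilon_{ij}=K_ip_{ij}/(1-p_{ij})$. Then $\Upsilon_{ij}\Upsilon_{ji}=e^{4\zeta_{ij}}$ on good edges.

Let $\psi_{ij}=(\Upsilon_{ij}-1)/(\Upsilon_{ij}+1)$ for good $i$, and $\psi_{ij}=0$ for bad $i$. The addition formula for $\tanh$ gives
\begin{equation}\label{eq:tanh}
\psi_{ij}+\psi_{ji}=(1+\psi_{ij}\psi_{ji})\tanh(2\zeta_{ij})\quad\text{on good edges.}
\end{equation}
For good $i$, with $y=k_ip_{ij}$ and $\vartheta=1-2/k_i$, we have
\[
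\psi_{ij}=\frac{y-1}{1+\vartheta y}=\frac{y-1}{1+\vartheta}-\frac{\vartheta\,(y-1)^2}{(1+\vartheta)(1+\vartheta y)}.
\]
The average of $y$ over $j\sim i$ is at most $1$. It follows that
\[
-\av_i(\psi)\ge\tfrac13\av_i(\alpha^2),\qquad |\psi|\le C|\alpha|,\qquad |\psi-\alpha|\le C(\alpha^2+|\alpha|/d).
\]
Let $\Delta=-\vE\psi$, so that $\Delta\ge\|\alpha\|_2^2/3$. By \eqref{eq:tanh} and Lemma \ref{lem:Zeta}, $\Delta\le Cd^{-2}+Cd^{-3/2}\sqrt\Delta$. Hence $\Delta\le Cd^{-2}$ and $\|\alpha\|_2\le C/d$.

Next, use $|\xi|\le d^{1/6}$ and $\av_o(\psi)\le0$ to get
\[
\vE[\psi_{oo'}\xi_{o'}]=\vE[(\psi_{oo'}+\psi_{o'o})\xi_{o'}]-\vE[\av_o(\psi)\xi_o]=O(\|\zeta\|_2+d^{1/6}\Delta+d^{-\infty})=O(d^{-3/2}).
\]
So $\vE[\alpha\,\xi_{o'}]=O(d^{-3/2})$ as well. With \eqref{eq:beta}, this gives
\begin{equation}\label{eq:alpha}
\vE\alpha^2=O(d^{-2}),\qquad \vE[\alpha\beta]=O(d^{-2}).
\end{equation}

\emph{Comparison.} Write $p=p_{oo'}$ and $u=u_{oo'}$. By the definition of $\kappa$,
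\begin{align*}
2(1-\kappa_{o'o})&\ge2(1-\kappa_{o'o})\sqrt{(1-p)(1-u)}\\
&=\sum_l(\sqrt{p_{ol}}-\sqrt{u_{ol}})^2-(\sqrt p-\sqrt u)^2-(\sqrt{1-p}-\sqrt{1-u})^2 .
\end{align*}
If $o$ is good, the sum is at least $\av_o((\alpha-\beta)^2)$. If also $u\le1/2$, the two subtracted terms total at most $9(\alpha-\beta)^2/k_o$. These two conditions fail with probability $O(d^{-\infty})$. Therefore
\[
8d\,(1-\kappa_{o'o})\ge1+Y_1-Y_2,\qquad Y_1=4d\,\av_o(\beta^2-2\alpha\beta)-1,
\]
where $Y_2\ge0$ and $\vE Y_2=O(1/d)$.

By \eqref{eq:beta} and \eqref{eq:alpha}, $\vE Y_1=O(1/d)$. Also $\vE Y_1^2=O(1/d)$, because $\av_o(\alpha\beta)^2\le\av_o(\alpha^2)\av_o(\beta^2)$, and $\av_o(\beta^2)\le1/d$ outside an event of probability $O(d^{-\infty})$.

Finally let $\tilde\pi=\min(\pi,4)$. The hypothesis gives $\|\tilde\pi-1\|_2^2\le9C_1/d$ and $\vE\tilde\pi\ge1-4C_1/d$. Hence
\[
8d\,\vE[\pi(1-\kappa_{o'o})]\ge\vE[\tilde\pi\,(1+Y_1-Y_2)]\ge1-O(1/d).\qedhere
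\]
\end{proof}

\begin{lemma}\label{lem:Mixing}
Let $\nu$ be $\bS_\ell$ conditioned on an event that is invariant under reversing the path and has probability at least $e^{-\ell/d}$. Let $\pi$ be the density, with respect to $\vE$, of the tree seen from a uniformly chosen edge $(v_{m-1},v_m)$ under $\nu$. Then $\pi$ is symmetric and $\|\sqrt\pi-1\|_2^2\le C/d$.
\end{lemma}

\begin{proof}
The density exists and is symmetric, by mass transport. Under $\bS_\ell$ the degrees along the path are independent, with means at most $d+2$. The relative entropy of $\nu$ with respect to $\bS_\ell$ is at most $\ell/d$. The Donsker-Varadhan inequality therefore gives
\[
\E_\nu\sum_{m<\ell}\log(k_{v_m}/d)\le3\ell/d,\qquad \E_\nu\#\{m<\ell:v_m\text{ bad}\}\le2\ell/d .
\]

Let $N(T)$ be the number of endpoints $v$ for which the event holds. Under $\nu$, the law of $T$ is biased by $N$, and given $T$ the endpoint is uniform among these $N$ vertices. So the conditional entropy of the path is
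\[
\frac{\E[N\log N]}{\E N}\ge\log\E N\ge\ell\log d-\ell/d.
\]
Hence, given $T$, the path has mean relative entropy at most $4\ell/d$ with respect to simple random walk.

Put $f_i=\av_i(\pi)^{1/2}$. The chain rule and data processing give $\vE[\pi\log(\pi/f_o^2)]\le4/d$. So $\|\sqrt\pi-f_o\|_2^2\le4/d$, and the same holds for $f_{o'}$ by symmetry. Also $\vE[f_o^2;\,o\text{ bad}]\le2/d$.

Let $\phi=(f-\bar f)1_{\rm good}$, where the constant $\bar f\in[0,2]$ is chosen so that $\E\phi_o=0$. Then
\[
\|\phi_o-(f_o-\bar f)\|_2^2\le C/d,\qquad \|\phi_o-\phi_{o'}\|_2^2\le C/d.
\]
Lemma \ref{lem:Witness} gives $\vE[\phi_o\phi_{o'}]\le4d^{-1/2}\|\phi_o\|_2^2$, so $\|\phi_o\|_2^2\le C/d$. Thus $\|\sqrt\pi-\bar f\|_2^2\le C/d$. Since $\|\sqrt\pi\|_2=1$, the claim follows.
\end{proof}

\subsection{Upper bound on $\rho$}

Let $\gamma=\frac1{8d}-C_3d^{-2}$, with $C_3$ a large constant. Suppose $B_\ell(\gamma)\ge e^{-\ell/d}$. Apply Lemma \ref{lem:Mixing} to the event that defines $B_\ell(\gamma)$. On this event $J(o,v)\le\gamma\ell$, so the resulting symmetric density satisfies $\vE[\pi(1-\kappa_{o'o})]\le\gamma$. This contradicts Lemma \ref{lem:Kappa}.

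Hence $B_\ell(\gamma)<e^{-\ell/d}$ for all $\ell$. Lemma \ref{lem:Hellinger} gives
\[
\rho\le\sqrt s\,e^{-\gamma}=\sqrt d\,\Big(1-\frac1{8d}+O(d^{-2})\Big).
\]
Together with the lower bound, this proves $\lambda_c(d)=1+\frac1{8d}+O(d^{-2})$. \qed

\end{document}
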